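\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}{Remark}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\NN{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\EE{\mathbb{E}}
\def\CCI{\overline{\CC}}
\def\id{\mathrm{id}}
\def\dist{\mathrm{dist}}
\def\ep{\varepsilon}

\begin{document}

\title{Conformal and packing measures for\\ expanding rational semigroups with overlaps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a finitely generated expanding rational semigroup that contains no M\"obius map and no conjugate of a power map, and whose Bowen parameter $\delta$ is less than $2$ (less than $1$ if the Julia set lies on a circle). Assuming only that the generators satisfy no relation, we show that the overlaps in the Julia set have box dimension strictly less than $\delta$. We deduce that there is a unique conformal measure, and that it is the normalized $\delta$-dimensional packing measure. No open set condition, transversality or genericity is required.
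\end{abstract}

\section{Introduction}

A {\bf rational semigroup} $G$ is a set of non-constant rational maps of $\CCI$ that is closed under composition (see \cite{HM}). Its {\bf Julia set} $J(G)$ consists of the points near which $G$ is not a normal family. If $G=\langle f_1,\dots,f_m\rangle$, then
\[ J(G)=f_1^{-1}(J(G))\cup\dots\cup f_m^{-1}(J(G)), \]
and these pieces may overlap. We call $G$ {\bf free} if distinct words in the generators give distinct maps. We call $G$ {\bf expanding} if $J(G)\neq\emptyset$ and there are $C>0$ and $\lambda>1$ such that $\|g'(z)\|\geq C\lambda^n$ whenever $g$ is a product of $n$ generators and $g(z)\in J(G)$. The norm is the spherical one.

For expanding $G$, consider the operators
\[ N_t\psi(x)=\sum_{j=1}^m\sum_{f_j(y)=x}\|f_j'(y)\|^{-t}\psi(y) \]
on $C(J(G))$. There is exactly one pair $(\delta,\nu)$ of a number and a probability measure with $N_\delta^*\nu=\nu$ (\cite[Lemma 4.9]{S}). The {\bf Bowen parameter} $\delta$ is the zero of the pressure function. A probability measure $\mu$ on $J(G)$ is {\bf $t$-conformal} if $\mu(g(A))=\int_A\|g'\|^t\,d\mu$ for every $g\in G$ and every Borel set $A\subset g^{-1}(J(G))$ on which $g$ is injective.

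Sumi \cite{S} proved that
\begin{equation}\label{sumi}
\overline{\dim}_B J(G)\leq s(G)\leq s_0(G)\leq\delta,
\end{equation}
where $s(G)$ is the infimum of the exponents of subconformal measures and $s_0(G)$ is the critical exponent of the Poincar\'e series. Under the open set condition he proved equality in (\ref{sumi}), and he showed that the overlaps are $\nu$-null, that $\nu$ is the unique conformal measure, and that $\nu$ is the normalized Hausdorff measure. Sumi and Urba\'nski obtained similar results for semi-hyperbolic semigroups under a stronger open set condition \cite{SU1}.

In the presence of overlaps, earlier work concerns mainly dimension. Bowen's formula holds for almost every member of a transversal family \cite{SU2}, and exact dimensionality is studied in \cite{N}. For iterated function systems, the dimension formula holds under exponential separation by Hochman \cite{Ho}, Rapaport \cite{R}, and Feng and Rapaport \cite{FR}. Such formulas allow subexponentially many pieces to overlap at a typical point, so they do not give a conformal measure. For conformal iterated function systems, positivity of the Hausdorff measure at the Bowen parameter forces the open set condition \cite{PRSS}. Peres, Simon and Solomyak \cite{PSS} found that the packing measure is nevertheless positive for almost every parameter in certain self-similar families. Orponen \cite{O} showed that it can vanish for a self-similar set of dimension less than one.

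Our results hold for every parameter. Put $d(G)=1$ if $J(G)$ lies on a circle of $\CCI$, and $d(G)=2$ otherwise. We say that $G$ is {\bf non-special} if no element of $G$ has degree one or is M\"obius conjugate to a map $z^{\pm n}$.

\begin{thm}[{\bf Main Theorem A}]
Let $G=\langle f_1,\dots,f_m\rangle$ be expanding, non-special and free, with $\delta<d(G)$. Then
\[ \overline{\dim}_B\bigl(f_i^{-1}(J(G))\cap f_j^{-1}(J(G))\bigr)<\delta=\dim_H J(G)\qquad\text{for all } i\neq j. \]
In particular, equality holds throughout {\rm(\ref{sumi})}.
\end{thm}

\begin{thm}[{\bf Main Theorem B}]
Under the same assumptions, we have the following.
\begin{enumerate}
\item For $i\neq j$, the set $f_i^{-1}(J(G))\cap f_j^{-1}(J(G))$ is $\nu$-null and nowhere dense in $f_j^{-1}(J(G))$.
\item The measure $\nu$ is $\delta$-conformal. If $\mu$ is $t$-conformal, then $t=\delta$ and $\mu=\nu$.
\item There are $C,c>0$ such that, for all $0<r\leq1$ and $M\geq1$,
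\[ \nu\{x\mid \nu(B(x,r))>Mr^\delta\}\leq CM^{-c}. \]
\item The packing measure satisfies $0<\mathcal P^\delta(J(G))<\infty$, and
\[ \nu=\frac{\mathcal P^\delta|_{J(G)}}{\mathcal P^\delta(J(G))}. \]
\end{enumerate}
\end{thm}

\begin{rem}
Freeness is necessary. If there is a relation, then $\nu$ is not conformal and $\dim_HJ(G)<\delta$ (Remark \ref{converse}). Statement 3 cannot be improved to a bound at every point, and packing measure cannot be replaced by Hausdorff measure (Example \ref{ex1}). Power maps cannot be allowed without restriction (Example \ref{ex2}).
\end{rem}

\begin{rem}
For $\delta>d(G)$, Main Theorem A and statement 4 are false for trivial reasons. We do not treat the borderline case $\delta=d(G)$. Nor do we decide whether a semigroup with relations has a conformal measure of some smaller exponent.
\end{rem}

The dimension formula is only a first step (Lemma \ref{dimension}). The main work is the power saving for overlaps (Proposition \ref{overlap}). To prove it, we follow the relative position of two overlapping pieces through the scales. If there were no power saving, these relative positions would carry almost no entropy. In the limit they relate generalized Poincar\'e functions of $G$. A transcendental limit reveals part of the past itinerary, and so carries entropy. An algebraic limit belongs to a finite system of curves, and we show that it is exponentially unlikely to stay near such a system.

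Several ideas come from elsewhere. The generalized Poincar\'e functions are the analogues of the leaves of Lyubich and Minsky \cite{LM}. Their use for separation is related to the dual systems of B\'ar\'any, Kolossv\'ary and Troscheit \cite{BKT} and K\"aenm\"aki \cite{K}. Lemma \ref{deck} adapts Levin's argument on symmetries of Julia sets \cite{L}. For a single map, results related to Lemmas \ref{factor} and \ref{allpasts} appear in \cite{P} and \cite{BE}. Section \ref{entropy} and Lemma \ref{dimension} follow the entropy growth strategy of \cite{Ho,R,FR}, with local entropy averages as in \cite{HS}. We prove directly the version that we need, which concerns a Gibbs measure and dependent variables.

\section{Preliminaries}

From now until the examples, $G$ is expanding and non-special, $J=J(G)$, $d=d(G)$, and $\delta<d$. Logarithms are to base $2$. The letters $c,C$ denote positive constants that may change from line to line.

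\subsection{Rational semigroups}

By (\ref{sumi}), $J$ is nowhere dense and is not a full circle. We conjugate so that $J\subset\CC=\RR^2$, with $J\subset\RR$ if $d=1$, and we use the Euclidean metric. This multiplies $\nu$ by a smooth positive density. If $d=1$, all elements of $G$ are real.

Replacing the generators by all their products of a fixed length preserves $J,\delta,\nu$ and freeness (see \cite[Section 5]{S}). Each old overlap is contained in a finite union of new ones. We may therefore assume that there is $\rho>0$ such that all inverse branches of elements of $G$ are univalent maps $B(x,\rho)\to\CC$ for $x\in J$, and that those of the generators satisfy $|\phi'|\leq1/100$. We use Koebe's distortion theorem without comment.

Chebyshev and Latt\`es maps have critical points in their Julia sets, so they do not occur in $G$. By the classification of finite quotients of affine maps \cite{M}, no $f\in G$ has either of the following properties.
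\begin{itemize}
\item[(S1)] $f\circ X=X\circ R$, where $R$ is a power map of the sphere or an endomorphism of a torus, and $X$ is a non-constant meromorphic function on that surface.
\item[(S2)] There is $n:\CCI\to\NN\cup\{\infty\}$ with $\sum_w(1-1/n(w))=2$ such that $n(f(z))$ divides $n(z)\deg_zf$ for all $z$.
\end{itemize}
(In (S2), the Riemann--Hurwitz formula makes $f$ a self-covering of a Euclidean orbifold.)

\begin{lem}\label{nonreal}
If $d=2$, some element of $G$ has a repelling fixed point $p_*$ with non-real multiplier.
\end{lem}

\begin{proof}
A non-Latt\`es map whose repelling cycles all have real multipliers has its Julia set on a circle \cite[Theorem 1]{ES}. So, if the lemma fails, every $J(g)$ with $g\in G$ lies on a circle.

Let $f=f_1$, and let $\Sigma$ be the circle containing $J(f)$. For $h\in G$ and $y\in h^{-1}(J(f))$, the map $f^kh$ has a preimage of $y$ close to $y$ when $k$ is large. The corresponding inverse branch has a fixed point close to $y$. Letting $k\to\infty$, we see that $h^{-1}(J(f))$ lies on a circle.

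Fix $g\in G$, and let $\Sigma_l$ be the circle containing $(gf^l)^{-1}(J(f))$. These sets accumulate at all points of $J(f)$, so $\Sigma_l\to\Sigma$. Let $M_l$ be the product of the reflections in $\Sigma$ and $\Sigma_l$. Then $M_l\to\id$ and $fM_{l+1}=M_lf$. Thus $M_l$ permutes the critical values of $f^2$. There are at least three of these, because $f$ is not conjugate to a power map. Hence $M_l=\id$ for large $l$, and therefore $M_0=\id$. So $g^{-1}(J(f))\subset\Sigma$ for all $g$, which gives $J\subset\Sigma$, a contradiction.
\end{proof}

\subsection{Coding of inverse branches}

Fix $K$ large in terms of the derivatives of the $f_j$ on $f_j^{-1}(J)$. Put $\rho_1=\rho/K^3$ and $\rho_0=\rho_1/K^3$. Take a maximal $\rho_0/2$-separated set $\{p_j\}\subset J$, containing $p_*$ if $d=2$, and let $D_j=B(p_j,\rho_0)$.

For each inverse branch $\phi$ of each generator on $D_j$, choose a point $p_i$ nearest to $\phi(p_j)$ and draw an edge $e$ from $i$ to $j$ with $\phi_e=\phi$. Then $\phi_e(\overline{D_j})\subset D_i$. Keep a minimal non-empty set of vertices that contains the initial vertex of every edge ending in it. The resulting graph is strongly connected.

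For a path $u=e_1\cdots e_n$ ending at $j$, put
\[ \phi_u=\phi_{e_1}\circ\dots\circ\phi_{e_n},\qquad r_u=|\phi_u'(p_j)|. \]
Paths ending at $j$ correspond bijectively to pairs consisting of a word in the generators and an inverse branch of that word on $D_j$. An infinite path $\omega$ codes a point $\pi\omega\in J$. We write $[u]$ for the set of infinite paths beginning with $u$. For an integer $t\geq0$, let $\omega_t$ be the shortest prefix $u$ of $\omega$ with $r_u\leq2^{-t}$. Every prefix is of this form.

The coded points form a closed backward invariant infinite set, so they fill $J$. Pulling back codings and passing to a limit, we see that every forward orbit that stays in $J$ is coded by a path with the same sequence of generators. If $d=2$, the branch fixing $p_*$ gives a loop $\beta$ at the vertex $p_*$, with non-real multiplier.

The sum of $r_u^\delta$ over paths of length $n$ ending at $j$ is $N_\delta^n1(p_j)\asymp1$. The theory of Gibbs measures \cite{MU} gives a probability measure $\PP=\sum_i\PP_i$, where $\PP_i\neq0$ lives on the paths starting at $i$, such that
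\[ d\PP(u\omega)=|\phi_u'(\pi\omega)|^\delta\,d\PP_j(\omega)\qquad(u\text{ ends at }j). \]
Thus $\PP[u]\asymp r_u^\delta$, and the same holds for the associated stationary two-sided measure. Since $N_\delta^*$ fixes $\pi_*\PP$, we have $\pi_*\PP=\nu$.

Any given path has conditional probability at least $c$ of occurring within the next $C$ steps. This has two standard consequences. First, the probability that $\omega_t$ avoids a given path is $O(2^{-ct})$. Second, since each cylinder contains two subcylinders of bounded relative depth with separated images,
\begin{equation}\label{frostman}
\nu(B(x,r))\leq Cr^c .
\end{equation}

\subsection{Leaves}

A {\bf past} of $x_0\in J$ is a sequence of generators $f_{a_k}$ and points $x_k$ with $f_{a_k}(x_k)=x_{k-1}$ for $k\geq1$. Put $g_k=f_{a_1}\circ\dots\circ f_{a_k}$. By Koebe's theorem and the uniform contraction of inverse branches,
\[ \Psi(z)=\lim_{k\to\infty}g_k\bigl(x_k+z/g_k'(x_k)\bigr) \]
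exists near $0$. Applying this to the tails of the past gives locally uniform convergence on $\CC$, uniformly over all pasts. These meromorphic functions depend continuously on the past and form a compact family. We call them, and their affine reparametrizations, {\bf leaves}. They have the following properties.
\begin{itemize}
\item[(L1)] $\Psi=g_k\circ\Psi_k$, where $\Psi_k$ is a leaf of the past $(x_k,x_{k+1},\dots)$. In particular $\Psi$ is transcendental.
\item[(L2)] For $x\in J$, the map $\Psi$ sends each component of $\Psi^{-1}(B(x,\rho))$ bijectively onto $B(x,\rho)$. By Picard's theorem, it takes every value in $J$.
\item[(L3)] If $\Psi(\zeta)\in J$, then $\Psi(\zeta+z/\Psi'(\zeta))$ is the leaf of the past $(\Psi_k(\zeta))_k$. Consequently $g\circ\Psi$ is a leaf for every $g\in G$.
\end{itemize}
For (L2) and (L3), use (L1) with $k$ large. Then $\Psi_k$ is almost affine on any given compact set, and its inverse extends to $B(x_k,\rho)$.

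The pasts of $p_j$ correspond to the left-infinite paths $\hat u$ ending at $j$. We write $\Psi_{\hat u}$ for the leaf, and $\Psi_{\hat u}^{-1}$ for its inverse on $B(p_j,\rho)$ that sends $p_j$ to $0$.

\section{Relations between leaves}

Suppose that a leaf factors as $\Psi=X\circ\Theta$, where $\Theta:\CC\to S$ and $X:S\to\CCI$ are holomorphic and $S$ is a compact Riemann surface. Let $S_k$ be the compact surface whose function field is generated by $\Theta^*\CC(S)$ and $\Psi_k$. It comes with maps $R_k:S_k\to S$ and $X_k:S_k\to\CCI$ satisfying $XR_k=g_kX_k$. Since $\Theta$ lifts to $S_k$, the genus of $S_k$ is at most one.

\begin{lem}\label{factor}
For every $E$ there are a finite set $V_E$ and an integer $k_E$ such that the following hold whenever $\deg X\leq E$.
\begin{enumerate}
\item The critical values of $X$ lie in $V_E$.
\item $R_{k_E}$ has at least three critical values. In particular, $S$ is a sphere.
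\end{enumerate}
\end{lem}

\begin{proof}
The degrees of the $X_k$ do not increase, so each $X_k$ has at most $2E$ critical values. Fix $n$ with $2^n>2E$. There is $k\leq En$ with $\deg X_k=\deg X_{k+n}$. Then $S_{k+n}$ is the whole normalized fiber product of $X_k$ and $h=f_{a_{k+1}}\circ\dots\circ f_{a_{k+n}}$. A critical value of $X_k$ that is regular for $h$ would give at least $2^n$ critical values of $X_{k+n}$, so there is none. Hence every critical value of $XR_k=g_kX_k$ is a critical value of $g_{k+n}$. This proves statement 1. It follows that there are finitely many pairs $(S,X)$ up to isomorphism.

Suppose that $k$ is very large and $R_k$ has at most two critical values. Then either the $S_j$, $j\leq k$, are tori, or they are spheres with two marked points and the maps between them are cyclic covers branched at those points. In the second case, for $j\leq k-n$, apply statement 1 to $S_{j+n}\to S_j\to\CCI$. It shows that $X_j$ sends the marked points into a fixed finite set. So in both cases two of the (marked) pairs $(S_j,X_j)$ are isomorphic. The product of the generators between them satisfies (S1), which is impossible.
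\end{proof}

A {\bf curve} means an irreducible algebraic curve in $\CCI\times\CCI$. It {\bf carries} a pair of leaves $(\Psi,\Phi)$ if it contains $(\Psi(z),\Phi(z))$ for all $z$.

\begin{lem}\label{finitecurves}
For every $E$, only finitely many curves whose two projections have degree at most $E$ carry a pair of leaves.
\end{lem}

\begin{proof}
Let $S$ be the normalization of such a curve, with projections $X,Y$. Each of $(S,X)$ and $(S,Y)$ has finitely many isomorphism types. It remains to count the M\"obius identifications between the two copies of $S$. Both leaves factor through $S_{k_E}$, via $XR_{k_E}$ and $YR_{k_E}$, and these maps have degree at most some $E'$. So the critical values of $R_{k_E}$ lie in $X^{-1}(V_{E'})\cap Y^{-1}(V_{E'})$. There are at least three of them, which leaves finitely many identifications.
\end{proof}

\begin{lem}\label{deck}
There is $\ep_*>0$ with the following property. Let $g$ be an element of $G$ or a leaf, let $g(z)\in J$, and let $0<r\leq1$. If $\tau$ is holomorphic on $B(z,r)$, $|\tau-\id|\leq\ep_*r$ and $g\circ\tau=g$, then $\tau=\id$.
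\end{lem}

\begin{proof}
For a leaf, conjugate $\tau$ by $\Psi_k$ with $k$ large. This reduces the claim to the case $g\in G$. Consider a sequence of counterexamples with constants $\ep\to0$.

Put $b=\tau(z)-z$ and $\ell=b/\sqrt\ep$. Since $g$ is injective on $B(z,c/|g'(z)|)$, we have $|bg'(z)|\geq c$. Thus $|\ell|\leq\sqrt\ep\,r$ and $|\ell g'(z)|\to\infty$. On $B(z,r/2)$ we have $|\tau'-1|\leq2\ep$. So in the coordinate $z+\ell\zeta$ the map $\tau$ is
\[ \zeta\mapsto\zeta+\sqrt\ep+O(\ep|\zeta|). \]
Split the word as $g=\tilde g\circ h$ with $|\ell h'(z)|\asymp1$. Along a subsequence, $h(z+\ell\zeta)$ tends to a leaf $\Psi$, and the uniform probability on $\tilde g^{-1}(g(z))$ tends to a measure $\mu$ on $J$. The map $\tau$ preserves the counting measure on $g^{-1}(g(z))$, and its iterates approximate real translations. Hence $\Psi^*\mu$ is invariant under all real translations. It is non-zero by (L2).

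So $\Psi^*\mu$ is the product of Lebesgue measure on $\RR$ and a measure on the imaginary axis. The support of the latter is nowhere dense, because $J$ is. Take two points of $\mathrm{supp}\,\Psi^*\mu$ with the same image, and let $A$ be the local map between them with $\Psi A=\Psi$. It preserves $\Psi^*\mu$, so it sends horizontal segments of the support to horizontal segments. By uniqueness of conditional measures, $A'$ is constant on almost every such segment. Therefore $A$ is affine.

The affine symmetries of $\Psi$ are thus transitive on the fibers over the infinite set $\mathrm{supp}\,\mu$. They form an infinite discrete group of isometries, so its translation subgroup $\Lambda$ has finite index. On $\CC/\Lambda$, the function $\Psi$ takes infinitely many values only finitely often. By Picard's theorem it extends meromorphically to the compactification $S$ of $\CC/\Lambda$.

The same reasoning applies to $\Psi_k$ and $g_k^*\mu$, and gives a subgroup $\Lambda_k\subset\Lambda$ of finite index. Then $R_k$ is a factor of the compactified covering $\CC/\Lambda_k\to\CC/\Lambda$, so it has at most two critical values for every $k$. This contradicts Lemma \ref{factor}.
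\end{proof}

\begin{lem}\label{lifts}
Let $\Gamma$ be a curve that meets $J\times J$, and let $\mathcal F$ be a compact family of pairs of leaves. Only finitely many curves $\Gamma'$ carry a member of $\mathcal F$ and satisfy $(g\times h)(\Gamma')=\Gamma$ for some $g,h\in G\cup\{\id\}$.
\end{lem}

\begin{proof}
Let $\Omega$ be the normalized spherical area form. The Ahlfors--Shimizu characteristic centered at $\zeta$ is
\[ \mathbf T_\zeta(r,\Psi)=\int_0^r\frac{ds}{s}\int_{B(\zeta,s)}\Psi^*\Omega. \]
All generators have degree at least two, so summing a geometric series gives $g^*\Omega/\deg g=\Omega+dd^c\psi_g$ with $\psi_g$ bounded uniformly in $g$. Let $X,Y$ be the projections on the normalization of $\Gamma$, with degrees $e_1,e_2$. The form $X^*\Omega/e_1-Y^*\Omega/e_2$ also has a bounded potential. So if $\Gamma'$ carries $(\Psi,\Phi)$, Jensen's formula gives
\begin{equation}\label{nev}
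\frac{\deg g}{e_1}\bigl(\mathbf T_\zeta(r,\Psi)+O(1)\bigr)=\frac{\deg h}{e_2}\bigl(\mathbf T_\zeta(r,\Phi)+O(1)\bigr)
\end{equation}
for all $\zeta$ and $r$, with constants depending only on $G$ and $\Gamma$.

On a compact family of non-constant functions, $\mathbf T_0(r,\cdot)$ is bounded for each $r$ and tends uniformly to infinity with $r$. Taking $\zeta=0$ and a large fixed $r$, we get $\deg g\asymp\deg h$. Next suppose that $\Psi(\zeta),\Phi(\zeta)\in J$, and take $r=\max\{|\Psi'(\zeta)|^{-1},|\Phi'(\zeta)|^{-1}\}$. By (L3), one characteristic in (\ref{nev}) is bounded, hence both are. By (L3) again,
\begin{equation}\label{comparable}
|\Psi'(\zeta)|\asymp|\Phi'(\zeta)|.
\end{equation}

Fix a point $\gamma$ of the normalization of $\Gamma$ over some $(x,y)\in J\times J$. Let $e_1'$ be the degree of the first projection of $\Gamma'$. The lift of $(\Psi,\Phi)$ to the normalization of $\Gamma'$ has dense image. By (L2) for $g\Psi$, every point of this normalization above $x$ is therefore attained, and is unramified over $x$. So there are $e_1'\deg g/e_1$ points above $\gamma$. At least $e_1'/e_1$ of them have the same first coordinate $x'\in g^{-1}(x)$.

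These points give distinct branches $\tau_1,\tau_2,\dots$ of $\Phi\circ\Psi^{-1}$ at $x'$, and all the maps $h\circ\tau_k$ coincide. By (L2) and (\ref{comparable}), the $\tau_k$ lie in a compact family of univalent maps on a disc of fixed radius. By Lemma \ref{deck}, applied to $h$ and $\tau_k\tau_l^{-1}$, they are uniformly separated. Hence $e_1'$ is bounded. The same holds for the other projection, and Lemma \ref{finitecurves} applies.
\end{proof}

\begin{lem}\label{allpasts}
Let $\sigma$ be a holomorphic germ at $x\in J$. Suppose that, for the leaf $\Psi$ of every past of $x$, the germ $\sigma\circ\Psi$ extends to a leaf. Then $\sigma$ is algebraic.
\end{lem}

\begin{proof}
Let $\Pi$ be the Poincar\'e function of $f=f_1$ at a repelling fixed point. It is a leaf, and it omits only the exceptional points of $f$. It is a covering over the complement of the closed postcritical set $P_f$, which is countable because $f$ is hyperbolic.

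By (L3), the germ $\sigma\circ\Pi$ at any point of $\Pi^{-1}(x)$ extends to a leaf. Lifting paths, we see that $\sigma$ continues along every path in $\CCI\setminus P_f$. Moreover, each resulting branch composed with $\Pi$ extends to a leaf from any preimage of the endpoint. So if $\Pi$ has local degree $k$ at some point over $w$, then every branch of $\sigma$ near $w$ is meromorphic in the $k$-th root of a local coordinate.

Let $n(w)$ be the greatest common divisor of these degrees, with $n(w)=\infty$ at omitted values. Away from the omitted values, $\sigma$ has only algebraic singularities, with branching order dividing $n(w)$ over $w$. Nevanlinna's ramification theorem gives $\sum(1-1/n(w))\leq2$. The functional equation of $\Pi$ shows that $n(f(z))$ divides $n(z)\deg_zf$. As (S2) fails, the sum is less than $2$. Thus the orbifold $(\CCI,n)$ has finite fundamental group, and $\sigma$ has finitely many branches. If $f$ has no exceptional point, we are done.

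Otherwise, use a coordinate in the source in which $f$ is a polynomial. Then $n>1$ at no more than one finite point, so $\sigma$ is a meromorphic function on $\CC$ of $(z-a)^{1/n}$ for some $a$ and $n$. Suppose that this function is transcendental. Then branches of $\sigma$ take values in $J$ at points $w_l\to\infty$. Choose $k_l\to\infty$ and $z_l\in f^{-k_l}(w_l)$ in a fixed compact part of the B\"ottcher domain, at a fixed positive distance from $P_f$. Near $z_l$, the function $\sigma\circ f^{k_l}$ is invariant under the B\"ottcher rotation by the angle $2\pi n/(\deg f)^{k_l}$. Lifting by $\Pi$, we obtain non-trivial symmetries of the leaves $\sigma\circ f^{k_l}\circ\Pi$ that contradict Lemma \ref{deck}.
\end{proof}

\section{Relative positions of pieces}

\begin{df}
A {\bf state} consists of vertices $i,j$ and a univalent map $\sigma:B(p_i,100\rho_1)\to\CC$ with
\[ K^{-1}\leq|\sigma'(p_i)|\leq K,\qquad \dist(\sigma(D_i),p_j)\leq K\rho_0. \]
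We compare states with the same vertices by the supremum norm on $B(p_i,\rho_1)$. The states form a compact space. For a state $\tau$ and paths $u,v$ starting at its two vertices, put
\[ \tau_{u,v}=\phi_v^{-1}\circ\tau\circ\phi_u. \]
A state $\sigma$ is {\bf matched by} $\hat u$ if $\Psi_{\hat v}^{-1}\circ\sigma\circ\Psi_{\hat u}$ is affine for some $\hat v$. Here $\hat u,\hat v$ are left-infinite paths ending at $i,j$.
\end{df}

If $\tau$ and $\tau_{u,v}$ are states, we can remove the final edges of $u$ and $v$ one at a time so that all intermediate maps are states. It suffices to shorten $u$ when the derivative is less than one and $v$ otherwise, until one path is exhausted, and then to shorten the other.

For a long path $u$, the map $\phi_u$ is close to $\Psi_{\hat u}^{-1}$ up to an affine map, and $\tau$ is almost affine on its image. This gives the following fact.
\begin{itemize}
\item[(M)] If states $(\tau_n)_{u_n,v_n}$ tend to $\sigma$, and the paths $u_n$, read from the end, tend to a left-infinite path $\hat u$, then $\sigma$ is matched by $\hat u$.
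\end{itemize}

The pairs of leaves $(\Psi_{\hat u},\sigma\Psi_{\hat u})$ coming from matched states form a compact family. For a curve $\Gamma$ meeting $J\times J$, let $\mathcal A(\Gamma)$ be the set of matched states whose graph is mapped into $\Gamma$ by some $g\times h$ with $g,h\in G\cup\{\id\}$. The previous section gives:
\begin{itemize}
\item[(A1)] $\mathcal A(\Gamma)$ is finite, and there are only countably many matched algebraic states.
\item[(A2)] If $\sigma$ is not algebraic, the set of $\hat u$ that match it is closed and nowhere dense.
\end{itemize}
Indeed, (A1) follows from Lemmas \ref{lifts} and \ref{finitecurves}. If all $\hat u$ ending with a path $w$ match $\sigma$, then Lemma \ref{allpasts} applies to $\sigma\circ\phi_w^{-1}$, and this proves (A2).

\begin{lem}\label{track}
Given $\mathcal A=\mathcal A(\Gamma)$, there are $\ep_0>0$ and $n_0$ with the following property. Let $\tau$, $\tau_{u,v}$ and $\tau_{ua,vb}$ be states, where $u$ has at least $n_0$ edges and $a,b$ have at most one edge each. If $\tau_{ua,vb}$ is within $\ep_0$ of $\sigma\in\mathcal A$, then $\sigma=\tilde\sigma_{a,b}$ for some $\tilde\sigma\in\mathcal A$.
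\end{lem}

\begin{proof}
Take a sequence of counterexamples with $\ep_0\to0$ and $n_0\to\infty$. We may assume that $\sigma,a,b$ are constant and that $\tau_{u,v}\to\tilde\sigma$. Then $\tilde\sigma_{a,b}=\sigma$, and $\tilde\sigma$ is matched by (M). Hence $\tilde\sigma\in\mathcal A$, a contradiction.
\end{proof}

\begin{lem}\label{points}
There is a finite set $\mathcal T$ of algebraic states with the following property. Let $\ep>0$, let $q$ be large in terms of $\ep$, and let $t$ be large. Suppose that $\tau$ and $\tau_{u,v}$ are states, that $u,v$ end at the same vertex $j$, and that $r_u\geq2^{-2t}$. Suppose also that
\[ |\tau_{u,v}(z)-z|\leq2^{-10qt} \]
at $q$ points of $B(p_j,\rho_1)$ with mutual distances at least $2^{-2t}$. Then $\tau$ is within $\ep$ of $\mathcal T$. If moreover $G$ is free and $\tau=\id$, then $u=v$.
\end{lem}

\begin{proof}
Let $\mathcal A$ be associated with the diagonal, so that it contains the identity state at $j$. Shorten $(u,v)$ through states and pull the identity back along the removed edges. We claim that the pull-backs remain in $\mathcal A$ until the paths have bounded length.

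At each stage, the actual state and its companion in $\mathcal A$ differ by at most $2^{-10qt}$ at $q$ points with mutual distances at least $c2^{-4t}$. By Lagrange interpolation with the Cauchy remainder, their distance is at most
\[ C2^{-q}+2^{-10qt}(C2^{4t})^q . \]
This is less than $\ep_0$, so Lemma \ref{track} gives the next step, proving the claim.

We reach paths $u_0,v_0$ of bounded length such that $\tau_{u_0,v_0}$ is within $C2^{-q}$ of its companion. Let $\mathcal T$ be the set of states $\tilde\tau$ with $\tilde\tau_{u_0,v_0}\in\mathcal A$ for some paths of such bounded length. The first assertion follows by compactness and the identity theorem.

If $\tau=\id$, then $\tau_{u_0,v_0}$ has finitely many possible values, so for large $q$ it equals its companion. Then $\phi_u=\phi_v$, and freeness gives $u=v$.
\end{proof}

\section{Entropy growth}\label{entropy}

For $x\in\RR^d$, let $[x]_t$ be the dyadic cube of side $2^{-t}$ containing $x$. We write $H$, $I$ and $D(\cdot\|\cdot)$ for entropy, mutual information and relative entropy. Bi-Lipschitz changes of variable, and perturbations of size $O(2^{-t})$, change $H([X]_t)$ by $O(1)$.

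Let $\mu_u$ be the law of $\pi\omega$ under $\PP(\,\cdot\mid[u])$, and let $X_u$ have this law. Put
\[ \alpha=\liminf_{T\to\infty}\ \inf_u\frac1T H([X_u/r_u]_T). \]
Counting cylinders gives $\alpha\leq\delta<d$.

For a finite measure $\mu$ and a vector field $v$, define
\[ \Delta_r(\mu,v)=\sup\Bigl\{r\int v\cdot\nabla\varphi\,d\mu\ \Big|\ \|\varphi\|_\infty,\ r\|\nabla\varphi\|_\infty,\ r^2\|\nabla^2\varphi\|_\infty\leq1\Bigr\}. \]
This is convex in $\mu$ and subadditive in $v$. By the product and chain rules, each of the following operations increases it by at most a bounded factor plus $O(r)$: multiplying $r$ by a factor $\asymp1$; multiplying $\mu$ or $v$ by a function of bounded $C^2$ norm; transporting $(\mu,v)$ by a diffeomorphism that is bounded in $C^2$ together with its inverse.

\begin{lem}\label{rough}
There is $c_0>0$ such that, for every $T$, there is $T'$ for which
\[ \PP\bigl(\Delta_r(\mu_{\omega_t},e)> c_0\bigm|[u]\bigr)\geq c_0 \]
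whenever $e\in\RR^d$ is a unit vector and $2^{-t-T}\leq r\leq2^{-T'}r_u$.
\end{lem}

\begin{proof}
We first show that $\limsup_{r\to0}\Delta_r(\pi_*\PP_i,e_0)>0$ for some vertex $i$ and unit vector $e_0$. If not, then $\Delta_r(\mu,e)\to0$ uniformly over unit vectors $e$ and the laws $\mu$ of the $X_u/r_u$. The mollification $\mu^r$ at scale $r$ then satisfies $r\|\nabla\mu^r\|_{L^1}\to0$. Fix $R$ and take $r=2^{-t-R}$. By the Poincar\'e inequality, $\mu^r$ is asymptotically uniform, in total variation, on the dyadic cubes of side $2^{-t}$. So for all large $t$ the entropy of $\mu$ grows by at least $dR-O(1)$ between levels $t$ and $t+R$. This gives $\alpha=d$, a contradiction.

Choose $r_0\ll2^{-T}$ with $\Delta_{r_0}(\pi_*\PP_i,e_0)\geq c$, where $c$ does not depend on $T$. Let $T'$ be large in terms of $r_0$. Stop $\omega\in[u]$ at a prefix $w$ with $r_w\asymp r/r_0$.

Suppose that $d=2$. Consider the extensions $w_0=wa\beta^na'$ and $w_1=wa\beta^{n+1}a'$, where $a,a'$ are connecting paths of bounded length, $a'$ ends at $i$, and $n$ is a large constant. On $D_i$, the ratio $\phi_{w_1}'/\phi_{w_0}'$ is close to the non-real multiplier of $\beta$. Hence $e_0$ is a real linear combination of the fields $r_we/\phi_{w_0}'$ and $r_we/\phi_{w_1}'$, with coefficients bounded in $C^2$. It follows that $\Delta_r(\mu_{w_k},e)\geq c$ for $k=0$ or $k=1$. If $d=1$, a single bounded extension of $w$ ending at $i$ has this property.

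This extension has conditional probability at least $c$, and on its cylinder it is a prefix of $\omega_t$. By convexity, $\EE(\Delta_r(\mu_{\omega_t},e)\mid[u])\geq c$. Since $\Delta_r\leq1$ here, the lemma follows.
\end{proof}

\begin{lem}\label{sum}
For every $\eta>0$ there is $c\in(0,1]$ such that the following holds. If $u$ is a value of $\omega_{t_0}$, $X$ has law $\mu_u$, and $Z\in\RR^d$ is independent of $X$, then
\[ H([X+Z]_{t_0+n}\mid[Z]_{t_0})\geq\alpha n+c\bigl(H([Z]_{t_0+n}\mid[Z]_{t_0})-\eta n\bigr)-o(n), \]
uniformly in $u$, $t_0$ and $Z$.
\end{lem}

\begin{proof}
Write $X=\pi\omega$, with $\omega$ independent of $Z$. Put $L=100/c_0$ and fix $R$ large. Call a cube of level $s$ {\em branching} if it has two subcubes of level $s+R$, each of conditional $Z$-probability at least $2^{-3R}$, whose centers $z_1,z_2$ are at least $L2^{-s-R}$ apart. In any other cube, the conditional entropy of $[Z]_{s+R}$ is $O(\log L)\leq\eta R$. So, if $b_s$ is the probability that $[Z]_s$ is branching,
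\begin{equation}\label{branching}
H([Z]_{t_0+n}\mid[Z]_{t_0})\leq\eta n+2\sum_{t_0\leq s<t_0+n}b_s+O(R).
\end{equation}

Fix $T\gg R$, let $t-t_0$ be large in terms of $T$, and put $W=[X+Z]_{t+T}$. Consider a branching cube of level $s\in[t,t+T-R]$. Let $e$ be the direction of $z_2-z_1$ and let $r=2|z_2-z_1|/c_0$. By Lemma \ref{rough}, with probability at least $c_0$ the prefix $\omega_t$ admits a test function $\varphi$ with $r\int e\cdot\nabla\varphi\,d\mu_{\omega_t}\geq c_0$. Taylor's formula then gives
\[ \int\bigl(\varphi(x+z_2-z_1)-\varphi(x)\bigr)\,d\mu_{\omega_t}(x)\geq c_0^2/4. \]
The oscillation of $\varphi$ on a cube of side $2^{-s-R}$ is at most $c_0^2/100$. Hence, given $\omega_t$, the laws of $W$ conditioned on the two subcubes differ by a fixed amount in total variation. By Pinsker's inequality,
\[ I([Z]_{s+R};W\mid\omega_t,[Z]_s)\geq c_1b_s, \]
where $c_1>0$ depends on $R$ but not on $T$.

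By the definition of $\alpha$, we have $H(W\mid\omega_t,Z)\geq\alpha T-o(T)$. Using the chain rule for mutual information, we obtain
\begin{align*}
H(W\mid[X+Z]_t,[Z]_{t_0})&\geq H(W\mid\omega_t,[Z]_t)-O(1)\\
&=H(W\mid\omega_t,Z)+I(Z;W\mid\omega_t,[Z]_t)-O(1)\\
&\geq\alpha T-o(T)+\frac{c_1}{R}\sum_{s=t}^{t+T-R}b_s.
\end{align*}
Sum over $t$, divide by $T$, and use (\ref{branching}). Letting $n\to\infty$ and then $T\to\infty$ finishes the proof.
\end{proof}

\begin{prop}\label{growth}
For each $N$, let $\omega$ be a random infinite path and $\sigma$ a random map with finitely many possible values. Assume that $\sigma$ belongs to a fixed compact family of univalent maps near $\overline{D_i}$, where $i$ is the initial vertex of $\omega$, and that it is real if $d=1$. Let $Q$ be a finitely valued random variable, and suppose that
\[ \EE\,D\bigl(\mathrm{law}(\omega\mid\sigma,Q)\,\|\,\PP\bigr)=o(N). \]
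Put $Y=\sigma(\pi\omega)$. Then $H([Y]_N\mid Q)\geq\alpha N-o(N)$. If also $H([Y]_N\mid Q)\leq\alpha N+o(N)$, then $H([Y]_N\mid\omega,Q)=o(N)$.
\end{prop}

\begin{proof}
Fix $\eta>0$ and a large $n$. Adjoin to $Q$ a $2^{-n}$-approximation $\bar\sigma$ of $\sigma$ in $C^1$, chosen from a finite net. This changes the entropies by a bounded amount.

Let $n\leq t\leq N$ and $u=\omega_t$, and fix a point $x_u\in\pi[u]$. Put $Z=\sigma(x_u)/\bar\sigma'(x_u)-x_u$. Then
\[ Y=\bar\sigma'(x_u)(\pi\omega+Z)+O(2^{-t-n}). \]
The chain rule for relative entropy gives
\[ \sum_{t\leq N}\EE\,D\bigl(\mathrm{law}(\omega_{t+n}\mid\omega_t,\sigma,Q)\,\|\,\PP(\omega_{t+n}\in\cdot\mid\omega_t)\bigr)=o(N). \]
So, for all but $o(N)$ values of $t$, we may replace $\omega_{t+n}$ by a $\PP$-continuation of $u$ that is conditionally independent of $(\sigma,Q)$, at a cost $o(1)$ in total variation. The conditional entropies below involve boundedly many outcomes for each value of the condition, so they change by $o(1)$. Lemma \ref{sum} now gives
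\begin{align*}
H([Y]_{t+n}\mid[Y]_t,Q)&\geq H([Y]_{t+n}\mid u,[Z]_t,Q)-O(1)\\
&\geq\alpha n+c\bigl(H([Z]_{t+n}\mid[Z]_t,u,Q)-\eta n\bigr)-o(n)\\
&\geq\alpha n+c\bigl(H([Y]_{t+n}\mid[Y]_t,\omega,Q)-\eta n\bigr)-o(n).
\end{align*}
In the last step we conditioned further on $\omega$, after which $Y$ and $Z$ determine each other at both scales up to bounded ambiguity. Sum over $t$, divide by $n$, and let $N\to\infty$ and then $n\to\infty$. We get
\[ H([Y]_N\mid Q)\geq\alpha N+c\bigl(H([Y]_N\mid\omega,Q)-\eta N\bigr)-o(N). \]
Since $\eta$ is arbitrary, both assertions follow.
\end{proof}

\begin{cor}\label{small}
For every $\ep>0$ there is $c>0$ such that, for large $N$, a union of at most $2^{(\alpha-\ep)N}$ balls of radius $2^{-N}$ has $\nu$-measure at most $2^{-cN}$.
\end{cor}

\begin{proof}
Otherwise there is a sequence of such sets with measure $2^{-o(N)}$. Condition $\PP$ on them and apply Proposition \ref{growth} with $\sigma=\id$.
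\end{proof}

\section{Main Theorem A}

In this section we assume that $G$ is free.

\begin{lem}\label{dimension}
We have $\alpha=\delta=\dim_HJ$.
\end{lem}

\begin{proof}
By the definition of $\alpha$, along a sequence of $N$ there are laws for $\omega$, with densities $\asymp1$ with respect to some $\PP_i$, such that $H([\pi\omega]_N)=\alpha N+o(N)$. Fix $q$ as in the last assertion of Lemma \ref{points}, and put $t=\lfloor N/(20q)\rfloor$.

Write $\omega=U\omega'$ with $U=\omega_t$. Let $Q$ record the last vertex $j$ of $U$ and the cube $[\phi_U(p_j)]_t$, and let $z_Q$ be the center of that cube. Put $\sigma=2^t(\phi_U-z_Q)$ and $Y=\sigma(\pi\omega')$. Then
\[ H(Q)+H([Y]_{N-t}\mid Q)=\alpha N+o(N). \]
By Proposition \ref{growth}, the two terms are at least $\alpha t-o(N)$ and $\alpha(N-t)-o(N)$. Both bounds are therefore sharp, and the proposition gives $H([Y]_{N-t}\mid\omega',Q)=o(N)$.

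Take $q$ copies $\omega^1,\dots,\omega^q$ of $\omega'$ that are independent given $U$. Their mutual information with $U$ is $O(1)$. By (\ref{frostman}), the points $\pi\omega^k$ are $2^{-t}$-separated with probability $1-o(1)$. In that case Lemma \ref{points} shows that $U$ is determined by $Q$, the $\omega^k$ and the cubes $[\sigma(\pi\omega^k)]_{N-t}$. Hence
\[ \delta t+O(1)=H(U)\leq H(Q)+o(N)=\alpha t+o(N), \]
and $\alpha=\delta$.

By Corollary \ref{small} and the Borel--Cantelli lemma, $\nu([x]_N)\leq2^{-(\delta-\ep)N}$ for $\nu$-almost every $x$ and all large $N$. Together with (\ref{sumi}), this gives $\dim_HJ=\delta$.
\end{proof}

\begin{lem}\label{exact}
Let $u,v$ begin with different generators, and let $\sigma=\phi_v^{-1}\phi_u$ be a state. Then the set of $\omega$ with $\sigma(\pi\omega)\in J$ is closed and nowhere dense among the paths starting at the last vertex of $u$.
\end{lem}

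\begin{proof}
Suppose that the set contains $[w]$, and let $f_b$ be the first generator of $v$. Then $\pi[uw]\subset f_b^{-1}(J)$. For each $x\in J$, choose a forward orbit in $J$ that uses $f_b$ whenever possible. A path coding this orbit cannot contain $uw$. So $J$ is covered by $O(2^{(\delta-c)t})$ cylinders of size $2^{-t}$, contrary to Lemma \ref{dimension}.
\end{proof}

A {\bf neighbor} of $\omega$ at level $t$ is a path $\omega'_t$ with $|\pi\omega-\pi\omega'|\leq2^{-t}$. A {\bf rule with delay $T$} is a partially defined map $\omega\mapsto v$, with values in the paths of level $t$, such that each prefix $v_s$ is a function of $\omega_{s+T}$.

\begin{lem}\label{rules}
For every $\ep>0$ there are $T$ and $c>0$ with the following property. For large $t$ there is a family of at most $2^{\ep t}$ rules with delay $T$ that produces all level $t$ neighbors of every $\omega$ outside a set of $\PP$-measure at most $2^{-ct}$.
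\end{lem}

\begin{proof}
Put $\ep'=\ep/10$. Call an extension of a path from level $kT$ to level $(k+1)T$ {\em crowded} if more than $2^{\ep'T}$ such extensions of the same path lie within $C2^{-(k+1)T}$ of it. The crowded extensions are covered by $C2^{(\delta-\ep')T}$ balls of radius $2^{-(k+1)T}$. By Corollary \ref{small}, their conditional probability is at most $C2^{-cT}$.

For large $T$, the paths of level $t$ with more than $\ep't/T$ crowded steps thus have measure at most $2^{t/T}(C2^{-cT})^{\ep't/T}\leq2^{-c't}$. There are $O(2^{(\delta-c')t})$ of them. By Corollary \ref{small} again, the set of $\omega$ having such a neighbor has exponentially small measure.

Describe any other neighbor step by step. At each step give its index among the extensions that lie within $2^{-(k+1)T}$ of $\pi[\omega_{(k+1)T}]$. The index is at most $2^{\ep'T}$ at an uncrowded step and at most $C2^{2T}$ at a crowded one. The initial vertex and the last incomplete step cost a constant factor. So there are at most $2^{\ep t}$ index sequences, and each defines a rule.
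\end{proof}

Let $\mathcal O_N$ be the set of $\omega$ such that $\dist(\pi\omega,f_j^{-1}(J))\leq2^{-N}$ for some generator $f_j$ other than the first generator of $\omega$. The next proposition is the key to both main theorems.

\begin{prop}\label{overlap}
There are $C,c>0$ such that $\PP(\mathcal O_N)\leq C2^{-cN}$ for all $N$.
\end{prop}

\begin{proof}
Suppose instead that $\PP(\mathcal O_N)=2^{-o(N)}$ along a sequence. Let $\omega$ have the law $\QQ=\PP(\,\cdot\mid\mathcal O_N)$. Choose measurably a path $\tilde\omega$ with a different first generator and with $|\pi\omega-\pi\tilde\omega|\leq2^{-N}$. For $s\leq N/2$, the map
\[ \sigma_s=\phi_{\tilde\omega_s}^{-1}\circ\phi_{\omega_s} \]
is a state.

\medskip\noindent{\bf Step 1: choice of a time scale.}
For $t\leq N/2$, put $U=\omega_t$ and $V=\tilde\omega_t$, write $\omega=U\omega'$, and let $Y=\sigma_t(\pi\omega')$. We have $H(V\mid U)=o(N)$ uniformly in $t$: use Lemma \ref{rules} for $t\geq\ep N$, and the trivial bound $O(t+1)$ otherwise. Hence
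\[ \EE\,D(\mathrm{law}(\omega'\mid U,V)\,\|\,\PP)\leq D(\QQ\|\PP)+H(V\mid U)+O(1)=o(N). \]
The point $Y$ lies within $C2^{t-N}$ of $J$, so $H([Y]_{N-t})\leq\delta(N-t)+O(1)$. Since $\alpha=\delta$, Proposition \ref{growth} gives $H([Y]_{N-t}\mid\omega')=o(N)$, again uniformly in $t$.

By this uniformity, we can choose $t=t(N)\to\infty$ with $t=o(N)$ such that
\begin{equation}\label{ot}
-\log\PP(\mathcal O_N)+\EE\,D(\mathrm{law}(\omega'\mid U,V)\,\|\,\PP)+H([Y]_{N-t}\mid\omega')=o(t).
\end{equation}
In particular, an event of $\PP$-measure $2^{-ct}$ has $\QQ$-measure $o(1)$.

Let $\kappa$ be a weak limit of $t^{-1}\sum_{s=1}^t\mathrm{law}(\sigma_s)$. Every state in its support is matched, by (M), and maps some point of $J$ into $J$. If an open set has $\kappa$-measure at least $\eta$, then with $\QQ$-probability at least $\eta/3$ it contains $\sigma_s$ for at least $\eta t/2$ times $s\leq t$, once $N$ is large.

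\medskip\noindent{\bf Step 2: $\kappa$ has no atom at an algebraic state.}
Suppose that there is such an atom, of mass $\eta$. Let $\Gamma$ be its curve, so that the atom belongs to $\mathcal A=\mathcal A(\Gamma)$. Take $\ep_0$ from Lemma \ref{track}, and take $s_*$ so large that the lemma applies at all levels after $s_*$.

Suppose that $\sigma_s$ is within $\ep$ of $\mathcal A$. Pull the nearby element of $\mathcal A$ back by Lemma \ref{track}. Stop at the first level $s'<s$ at which it is more than $\ep_0$ from $\sigma_{s'}$, or at $s'=s_*$. Call $[s',s]$ a {\em run}, and let $\sigma^*\in\mathcal A$ be the pulled-back state. Given $L$, compactness and the identity theorem show that for small $\ep$ every run with $s'>s_*$ has length at least $L$. Selecting runs from the latest time backwards, we cover all times $s>s_*$ at which $\sigma_s$ is within $\ep$ of $\mathcal A$ by runs with disjoint interiors.

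There are finitely many possibilities for $\sigma_{s_*}$. So, for a constant $\ep_1>0$ depending only on $\mathcal A$, each run is of one of two kinds.
\begin{itemize}
\item[(a)] $s'=s_*$ and $\sigma_{s'}=\sigma^*$. Then $\sigma_k\in\mathcal A$ for all $s_*\leq k\leq s$.
\item[(b)] $\|\sigma_{s'}-\sigma^*\|\geq\ep_1$. If $\omega_s=\omega_{s'}a$, then $|\sigma_{s'}-\sigma^*|\leq C2^{-(s-s')}$ on $\pi[a]$.
\end{itemize}

For (a), apply Lemma \ref{exact} to the finitely many members of $\mathcal A$ that have the form considered there. For each vertex $i$, we obtain a path $w_i$ starting at $i$ such that those of them with first vertex $i$ map $\pi[w_i]$ to a positive distance from $J$. During a run of kind (a), $\omega$ therefore never continues with $w_i$ from the vertex $i$. So the set where such a run is longer than $\eta t/8$ has $\PP$-measure $O(2^{-ct})$.

For (b), the functions $\sigma_{s'}-\sigma^*$ lie in a compact family of non-zero holomorphic functions. The subset of $\overline{D_i}$ where such a function has modulus at most $r$ is covered by boundedly many discs of radius $Cr^c$. By (\ref{frostman}), its $\nu$-measure is at most $Cr^{c_2}$, where $c_2>0$ depends only on $\mathcal A$.

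Apply Lemma \ref{rules} with exponent $c_2\eta/32$, and discard its exceptional set. Fix a rule, and a family of non-overlapping intervals $[s',s]$ of length at least $L$ and total length at least $\eta t/4$. Under the rule, $\omega_{s'+T}$ determines $\sigma_{s'}$. Given $\omega_{s'+T}$, the $\PP$-probability that the two inequalities in (b) hold for some $\sigma^*\in\mathcal A$ is at most
\[ C_T2^{-c_2(s-s')}\leq2^{-c_2(s-s')/2}, \]
provided that $L$ is large. This event is determined by $\omega_s$. So all these events hold together with probability at most $2^{-c_2\eta t/8}$. There are at most $2^{c_2\eta t/32}$ rules and, for large $L$, at most $2^{c_2\eta t/32}$ families of intervals.

Thus, for small $\ep$, the event that $\sigma_s$ is within $\ep$ of $\mathcal A$ for $\eta t/2$ times has exponentially small $\PP$-measure. This contradicts Step 1.

\medskip\noindent{\bf Step 3: a non-algebraic state gives a contradiction.}
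By Step 2 and (A1), the support of $\kappa$ contains a non-algebraic state $\sigma^\circ$. Let $\mathcal T$ be as in Lemma \ref{points}. The finitely many states of the form $\tau\circ\sigma^\circ$ with $\tau\in\mathcal T$ are not algebraic. By (A2), there is a path $w$, ending at the first vertex of $\sigma^\circ$, such that no $\hat u$ ending with $w$ matches any of them. By (M) and compactness, there is $\ep>0$ with the following property.
\begin{itemize}
\item[($*$)] If $u$ is long and ends with $w$, then no state $\phi_v^{-1}\phi_u$ equals $\tau\circ\sigma$ with $\tau$ within $\ep$ of $\mathcal T$ and $\sigma$ within $\ep$ of $\sigma^\circ$.
\end{itemize}
Let $\eta>0$ be the $\kappa$-measure of the open $\ep$-neighborhood of $\sigma^\circ$, and take $q$ from Lemma \ref{points}.

Let $\omega^1,\dots,\omega^q$ be copies of $\omega'$ that are independent given $(U,V)$. Let $\mathcal Z$ record these paths, the cubes $[\sigma_t(\pi\omega^k)]_{N-t}$, and the last vertices of $U$ and $V$. By (\ref{ot}), we have $I(U,V;\mathcal Z)=o(t)$, and so
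\begin{equation}\label{info}
\EE\,D\bigl(\mathrm{law}(U\mid\mathcal Z)\,\|\,\PP(\omega_t\in\cdot)\bigr)=o(t).
\end{equation}
Recall that $\mu_1(A)\log(1/\mu_2(A))\leq D(\mu_1\|\mu_2)+1$ for probability measures $\mu_1,\mu_2$. With (\ref{ot}) and (\ref{frostman}), this shows that the points $\pi\omega^k$ are $2^{-t}$-separated with probability $1-o(1)$.

Fix a value $z$ of $\mathcal Z$ with this separation. Let $\mathcal U_z$ be the set of $u$ for which some value $(u,v)$ of $(U,V)$ is consistent with $z$. Call a suffix $a$ of a member of $\mathcal U_z$ {\em deficient} if $wa$ is a path but is not a suffix of any member of $\mathcal U_z$.

\smallskip\noindent{\em Claim.} Let $(u,v)$ be consistent with $z$. Suppose that $s$ is large and that the state $\sigma_s$ of this pair is within $\ep$ of $\sigma^\circ$. Write $u=u_sa$ and $v=v_sb$. Then $a$ is deficient.

\smallskip
To see this, suppose that a consistent pair $(\tilde u,\tilde v)$ has $\tilde u$ ending with $wa$. Write $\tilde u=\tilde u_{s'}a$ and $\tilde v=\tilde v_{s'}\tilde b$, where $s'=s+O(1)$, and denote the states of this pair by $\tilde\sigma_k$. Since $K$ is large, $\tau=\tilde\sigma_{s'}\circ\sigma_s^{-1}$ is a state, and so is
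\[ \tau_{b,\tilde b}=\tilde\sigma_t\circ\sigma_t^{-1}. \]
The latter moves each of the $q$ points $\sigma_t(\pi\omega^k)$ by at most $2^{t-N+1}\leq2^{-10qt}$. By Lemma \ref{points}, $\tau$ is within $\ep$ of $\mathcal T$. Then $\tilde\sigma_{s'}=\tau\circ\sigma_s$ contradicts ($*$), which proves the claim.

\smallskip
By the claim and Step 1, with probability at least $\eta/4$ the path $U$ belongs to the set $\mathcal U'_{\mathcal Z}$ of members of $\mathcal U_{\mathcal Z}$ that have at least $c\eta t$ deficient suffixes.

On the other hand, generate a path backwards under the stationary Gibbs measure. From each deficient suffix, it leaves the set of suffixes of $\mathcal U_z$ within a bounded number of steps with probability at least $c$. A left-infinite path has boundedly many suffixes $u$ with $r_u\asymp2^{-t}$. Hence $\PP(\omega_t\in\mathcal U_z')\leq C2^{-ct}$, uniformly in $z$. So the left side of (\ref{info}) is at least $ct-O(1)$. This contradiction completes the proof.
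\end{proof}

\noindent{\bf Proof of Main Theorem A:}
Lemma \ref{dimension} gives $\dim_HJ=\delta$. Every point of $f_i^{-1}(J)\cap f_j^{-1}(J)$, $i\neq j$, has a coding $\omega$ with $[\omega_N]\subset\mathcal O_{N-C}$. Each such cylinder has measure $\asymp2^{-\delta N}$. By Proposition \ref{overlap} there are $O(2^{(\delta-c)N})$ of them, so the overlap has upper box dimension at most $\delta-c$. \qed

\section{Main Theorem B}

\noindent{\bf Proof of Main Theorem B:}
By Proposition \ref{overlap}, the overlaps are $\nu$-null. They are nowhere dense in the pieces by \cite[Lemma 4.12]{S}. This is statement 1.

Next we prove statement 3. It suffices to take $r=2^{-N}$. Let $k\leq N$ be large, and call $\omega$ {\em bad} if, for some $s\leq N-k$, its tail after $\omega_s$ lies in $\mathcal O_{N-s-C}$. By Proposition \ref{overlap}, the bad paths have measure at most
\[ C\sum_{s\leq N-k}2^{-c(N-s)}\leq C2^{-ck}. \]
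Suppose that $\omega$ is not bad, and put $x=\pi\omega$ and $u=\omega_{N-k}$. By induction along $u$, every path coding a point of $B(x,r)$ begins with the same generators as $u$. Indeed, at level $s$ the two forward orbits are within $C2^{s-N}$ of each other, and only one generator keeps such points in $J$. The composition of these generators is injective on $B(x,cr_u)$. Hence there is at most one such initial path for each last vertex, and
\[ \nu(B(x,r))\leq Cr_u^\delta\leq C2^{k\delta}r^\delta. \]
Choosing $2^{k\delta}\asymp M$ proves statement 3. (For $M\geq r^{-\delta}$ the set in question is empty.)

For the remaining statements, we return to the original generators and the spherical metric. The equation $N_\delta^*\nu=\nu$ says that $\nu=\sum_j\|f_j'\|^{-\delta}f_j^*\nu$. The $j$-th summand lives on $f_j^{-1}(J)$. By statement 1 it equals $\nu$ there. This is conformality for $f_j$, and the chain rule extends it to $G$.

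Let $\mu$ be $t$-conformal. By \cite[Lemmas 4.8 and 4.10]{S}, we have $N_t^*\mu\geq\mu$ and $s(G)\leq t\leq\delta$. So $t=\delta$ by Main Theorem A. The function $\psi=\lim_nN_\delta^n1$ is strictly positive and fixed by $N_\delta$ (\cite[Lemmas 3.6 and 4.9]{S}). Its integral against the non-negative measure $N_\delta^*\mu-\mu$ is zero. Hence $N_\delta^*\mu=\mu$, and $\mu=\nu$. This proves statement 2.

Finally, $\nu(B(x,r))\geq cr^\delta$ for all $x\in J$ and $r\leq1$, by \cite[Lemmas 3.11 and 3.16]{S}. By statement 3 and Fatou's lemma,
\[ \liminf_{r\to0}\frac{\nu(B(x,r))}{r^\delta}<\infty\qquad\text{for $\nu$-almost every }x. \]
The density theorem for packing measure \cite[Proposition 2.2]{F} gives $0<\mathcal P^\delta(J)<\infty$. Under an injective conformal map, $\mathcal P^\delta$ transforms with Jacobian $\|g'\|^\delta$, and it has no atoms. So its normalized restriction to $J$ is $\delta$-conformal, and equals $\nu$ by statement 2. \qed

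\begin{rem}\label{converse}
Suppose that $G$ has a relation. Cancel common right factors. We obtain two words for one map $g$ in which the generators applied first, $f_i$ and $f_j$, are different. Then $g^{-1}(J)\subset f_i^{-1}(J)\cap f_j^{-1}(J)$ has positive $\nu$-measure. By \cite[Lemma 4.8]{S}, $\nu$ is not conformal. The covering argument of Lemma \ref{exact} gives $\overline{\dim}_BJ<\delta$.

So for expanding non-special $G$ with $\delta<d(G)$, the following are equivalent: $G$ is free; the overlaps are $\nu$-null; $\nu$ is conformal; $\mathcal P^\delta(J(G))>0$.
\end{rem}

\section{Examples}

\begin{ex}\label{ex1}
Let $a\notin\RR$ be small, let $f_\pm(z)=z^3\pm a(z-1)$, and let $G=\langle f_+,f_-\rangle$. The set $J(G)$ is close to the unit circle, where $|f_\pm'|$ is close to $3$. So $G$ is expanding, and $\delta$ is close to $\log6/\log3<2$.

A word of degree $n$ has the form $z^n\pm(an/3)z^{n-2}+\cdots$, where the sign is that of the generator applied first. Hence $G$ is free and non-special. The common fixed point $1$ has the non-real multipliers $3\pm a$, so $d(G)=2$. Both main theorems apply.

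The number of $g\in G$ with $|g'(1)|\asymp1/r$ tends to infinity as $r\to0$, and each contributes mass $\asymp r^\delta$ to $B(1,r)$. Thus $\nu(B(1,r))/r^\delta\to\infty$. By \cite[Main Theorem B]{S}, the open set condition fails for every open set.

Almost every path contains arbitrarily long prefixes of a coding of $1$. So the upper $\delta$-density of $\nu$ is infinite almost everywhere. Since $H^\delta|_{J(G)}\ll\nu$ by \cite[Lemma 3.16]{S}, we obtain
\[ H^\delta(J(G))=0<\mathcal P^\delta(J(G))<\infty. \]
\end{ex}

\begin{ex}\label{ex2}
Let $G=\langle z^4,\ e^{\sqrt{-1}}z^4,\ 2z^4\rangle$. A word is determined by its degree together with the modulus and argument of its coefficient, so $G$ is free. It is expanding, with $\delta=\log12/\log4<2$. Its Julia set consists of the circles for which $\log|z|$ lies in a Cantor set of dimension $1/2$. Thus $\dim_HJ(G)=3/2<\delta$, and the first two pieces of $J(G)$ coincide.
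\end{ex}

\end{document}
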